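# Two residually finite monsters: the problems of Kargapolov and Mann

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a non-abelian, torsion-free, residually finite group in which every subgroup is cyclic or of finite index. For every odd prime $p$ we also construct an infinite 2-generated residually finite $p$-group in which the centralizer of every nontrivial element is finite cyclic. These groups answer Problems 1.31 (Kargapolov) and 11.56 (Mann) of the Kourovka Notebook in the negative.

## 1. Introduction

Casolo, Dardano and Rinauro [CDR] proved that a group in which every subgroup is commensurable with a normal subgroup is finite-by-abelian-by-finite, provided its periodic quotients are locally finite. The proviso excludes Ol'shanskii's Tarski monsters [O1]. They recall the open question whether, for core-finite groups, it suffices to assume that the group is locally graded. The underlying issue is whether monsters can be residually finite. It has two classical formulations [K].

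* **Problem 1.31 (Kargapolov, 1965).** Is a residually finite group with the maximum condition on subgroups virtually polycyclic?
* **Problem 11.56 (Mann).** Does every infinite residually finite group, or $p$-group, contain an infinite abelian subgroup?

Both are recorded as open in 2026 [K, DEF].

**Previous results.** Without residual finiteness, Ol'shanskii's groups are counterexamples to both problems. Infinite abelian subgroups do exist in infinite locally finite groups (Hall–Kulatilaka, Kargapolov) and in infinite 2-groups (Held). Shalev [Sh] proved that a residually finite torsion group is locally finite if some finite 2-subgroup has finite centralizer. The closest known construction is due to Ershov and Jaikin-Zapirain [EJ]. They found infinite finitely generated residually finite $p$-groups whose *finitely generated* subgroups are finite or of finite index. Their theorem does not exclude infinite locally finite subgroups, so it settles neither problem.

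**New results.** Let $\mathcal C$ be the class of non-cyclic hyperbolic groups that act freely and cocompactly on a CAT(0) cube complex. It contains the free group of rank 2.

**Theorem A.** *Every group in $\mathcal C$ has a non-abelian, torsion-free, residually finite quotient in which every subgroup is cyclic or of finite index. This quotient satisfies the maximum condition and is not virtually polycyclic.*

**Theorem B.** *For every odd prime $p$ there is an infinite 2-generated residually finite $p$-group in which the centralizer of every nontrivial element is finite cyclic. In particular, all its abelian subgroups are finite.*

By Held's theorem, Theorem B fails for $p=2$. In the group of Theorem A every non-cyclic subgroup contains a normal subgroup of finite index, yet the conclusion of [CDR] fails.

We do not construct an infinite *periodic* residually finite group with all subgroups finite or of finite index. That problem from [EJ], and the core-finite question itself, remain open.

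The two proofs are independent. Theorem A is proved in §§2–3 and Theorem B in §§4–6.

## 2. Cubulations transverse to prescribed elements

Distances in a cube complex are measured in the 1-skeleton, and $N(W)$ denotes the carrier of a hyperplane $W$. After subdivision, every nontrivial element of a group in $\mathcal C$ has a combinatorial axis. The convex hull of a geodesic lies within uniformly bounded distance of it [H]. We also use the following results.

**(F1)** [A, HW, M]. Let $G\in\mathcal C$ act freely and cocompactly on a CAT(0) cube complex. Then $G$ is virtually special and residually finite, and products of quasiconvex subgroups are separable. For every $R$ there is a finite-index normal subgroup that does not swap the sides of any hyperplane, and for which distinct hyperplanes in one orbit have carriers at distance $>R$.

**(F2)** [Sa; BW, Theorem 1.4 and its proof]. Let $G$ be hyperbolic. Suppose that for any distinct $\xi,\eta\in\partial G$ we are given a quasiconvex subgroup $J$ and a $J$-invariant partition of $\partial G\setminus\Lambda J$ into two open sets separating $\xi$ from $\eta$. Then $G$ acts properly and cocompactly on a CAT(0) cube complex whose hyperplane stabilizers are commensurable with conjugates of the given subgroups.

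Fix $G\in\mathcal C$ and a cube complex on which it acts freely and cocompactly, with $\delta$-slim triangles, $\delta\ge1$. A *chain* is a sequence of vertex sets in which consecutive terms are at distance at most 1.

**Lemma 2.1.** *Let $D=(4\mu+3)\delta+1$. Let $\mathcal F$ be a family of convex vertex sets such that each ball of radius $2D$ meets at most $\mu$ of them. For every chain $F_0,\dots,F_n$ in $\mathcal F$, every geodesic from $F_0$ to $F_n$ lies in the $D$-neighbourhood of $\bigcup F_i$.*

*Proof.* Induct on $n$. We may assume the $F_i$ are distinct. Let $z$ be a vertex of the geodesic. Mark $F_0$ and every $F_i$ meeting $B(z,2D)$. At most $\mu+1$ terms are marked, and the others form at most $\mu+1$ runs, each a shorter chain.

Join the endpoints of the geodesic by at most $4\mu+3$ geodesic segments: one across each marked term, one across each run, and the connecting edges. Then $z$ is within $D-1$ of one of these segments. By induction, a segment across a run stays at distance $>D$ from $z$. All vertices of the other segments lie in $\bigcup F_i$. ∎

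The next proof bends hyperplanes along one another, in the spirit of Fioravanti–Hagen [FH].

**Proposition 2.2.** *Let $U\subset G\setminus\{1\}$ be finite. Then $G$ acts freely and cocompactly on a CAT(0) cube complex in which no nontrivial power of an element of $U$ stabilizes a hyperplane.*

*Proof.* **Step 1: a homomorphism detecting $U$.** Take a subgroup $N'$ from (F1) with $R=1$, and co-orient the hyperplanes $N'$-invariantly. Passing to powers, assume $U\subset N'$.

Let $u\in U$, and let $W$ cross an axis of $u$. The members of $N'W$ crossing this axis form finitely many $\langle u\rangle$-orbits, with representatives $W,g_1W,\dots,g_rW$. By (F1) there is a finite-index $N_0\lhd G$ inside $N'$ with $g_i\notin\langle u\rangle N_0\operatorname{Stab}(W)$ for all $i$. Then the only members of $N_0W$ crossing the axis are $\langle u\rangle$-translates of $W$, and they are all crossed in the same direction. Choose one $N_0$ that works for every $u\in U$.

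Let $\mathcal W_1,\dots,\mathcal W_m$ be the $N_0$-orbits of hyperplanes. Signed intersection with $\mathcal W_j$ defines a homomorphism $\varphi_j:N_0\to\mathbb Z$. For every conjugate $w$ of an element of $U$, some $\varphi_j$ is nonzero on $\langle w\rangle\cap N_0$. These $w$ form finitely many $N_0$-conjugacy classes. So there are positive integers $c_j$ such that $\varphi=\sum c_j\varphi_j$ is nonzero on every such $\langle w\rangle\cap N_0$.

Put $\mu=m2^m$ and take $D$ from Lemma 2.1.

**Step 2: a sparse family of hyperplanes.** Let $\gamma$ be a geodesic line joining distinct points $\xi,\eta\in\partial G$. If a hyperplane crosses $\gamma$ and its carrier does not diverge from one end of $\gamma$, the carrier is $\delta$-close to a subray. Only finitely many hyperplanes do this, since boundedly many carriers meet any $\delta$-ball.

We may therefore parametrize $\gamma$ so that the edge $\gamma[0,1]$ positively crosses a hyperplane $W$ whose carrier diverges from both ends. Put $z=\gamma(0)$. Choose $s_0>0$ with
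$$d(\gamma(\pm s_0),N(W))>D+2\delta+1,$$
and put $R=s_0+4D$.

Take $N_1\le N_0$ from (F1) for this $R$. Number the $N_1$-orbits of hyperplanes $0,\dots,n-1$. Write $o(V)$ for the number of the orbit of $V$, arranging that $o(W)=0$.

Let $f_j(x)$ be the signed number of members of $\mathcal W_j$ crossed by a path from $z$ to $x$. For $V\in\mathcal W_j$, the function $f_j$ is constant on the negative side of $N(V)$. Call this value $\lambda(V)$. Then $\lambda(gV)=\lambda(V)+\varphi_j(g)$ for $g\in N_0$.

On the conjugates of the elements $u^{|G:N_1|}$, $u\in U$, the map $\varphi$ takes finitely many values, all nonzero. Choose a prime $M>n(R+2)$ dividing none of them. Call $V$ *selected* if
$$\lambda(V)\equiv(R+2)\,o(V)\pmod M.$$
Then $W$ is selected, and:

(a) distinct selected members of one $\mathcal W_j$ have carriers at distance $>R$;

(b) every selected $V\ne W$ has $d(z,N(V))>R$.

Indeed, carriers at distance $\le R$ have $\lambda$-values differing by at most $R+1$. This forces equal values of $o$, hence equal hyperplanes. Similarly, $d(z,N(V))\le R$ forces $o(V)=0$, hence $V=W$.

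Let $f(x)$ be the signed count of selected hyperplanes from $z$ to $x$, with weight $c_j$ on $\mathcal W_j$. The finite-index subgroup
$$N_2=\{g\in N_1:\ \varphi_j(g)\equiv0\bmod M\text{ for all }j\}$$
preserves the selection. So $f(gx)=f(x)+\psi(g)$ for a homomorphism $\psi:N_2\to\mathbb Z$. We claim that
$$\psi(w^M)\equiv\varphi(w)\pmod M\qquad(w\in N_1).\tag{1}$$
Concatenate the translates, by $1,w,\dots,w^{M-1}$, of a path from $z$ to $wz$. If $\varphi_j(w)\not\equiv0$, each crossing of that path with $\mathcal W_j$ is selected in exactly one translate, so $\mathcal W_j$ contributes $c_j\varphi_j(w)$. Otherwise each crossing is selected in all translates or in none, and the contribution is $0$ modulo $M$. This proves (1).

By (1), $\ker\psi$ contains no nontrivial power of a conjugate of an element of $U$.

**Step 3: a wall.** A *face* of a selected hyperplane $V$ is a nonempty intersection of the vertex set of $N(V)$ with one halfspace of each other selected hyperplane. Its *edges* are its edges dual to $V$. Faces are convex. By (a), a ball of radius $2D$ meets at most $m$ selected carriers, hence at most $\mu$ faces. By (b), the face $F_0$ containing $\gamma[0,1]$ is the only face meeting $B(z,R)$.

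Call an edge *cut* if $f\ge1$ at exactly one endpoint. Either all or none of the edges of a face are cut. Call the face *active* in the first case. Thus $F_0$ is active. Let $Z$ be the set of edges of the faces joined to $F_0$ by chains of active faces. By Lemma 2.1, the set $|Z|$ of their endpoints is $D$-quasiconvex.

A square has an even number of cut edges, and either all or none of them lie in $Z$. By simple connectivity, $Z$ is the set of edges joining the two parts of a partition of the vertices.

The cut edges form finitely many $\ker\psi$-orbits, because $f$ is bounded on them. An element of $\ker\psi$ taking some edge of $Z$ into $Z$ preserves $Z$. Hence the subgroup $J\le\ker\psi$ preserving both parts acts cocompactly on $Z$, and it is quasiconvex.

We show that $\gamma$ crosses $Z$ exactly once. Suppose a vertex $y$ of $\gamma$ lies in one of these faces other than $F_0$. Then $d(z,y)>R$. Take a shortest chain $F_0,F_1,\dots,F_l\ni y$, and points $x'\in F_0$, $x\in F_1$ with $d(x,x')\le1$. By Lemma 2.1, $[x,y]$ stays at distance $>R-D$ from $z$. Also $[z,x']\subset N(W)$. So the point $\gamma(\pm s_0)$ on $[z,y]$ is more than $2\delta$ from the other three sides of the quadrilateral $z,x',x,y$. This is impossible, so $\gamma[0,1]$ is the only edge of $\gamma$ in $Z$.

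Finally, $d(\gamma(\pm s_0),|Z|)>D+\delta$. Since $|Z|$ is $D$-quasiconvex and contains $z$, neither $\xi$ nor $\eta$ lies in $\Lambda J$. The partition therefore separates them, and (F2) applies. The resulting action is free because $G$ is torsion-free. ∎

## 3. Proof of Theorem A

We use the following theorem of Futer and Wise.

**(F3)** [FW, Lemmas 3.3, 3.4 and Theorem 3.5]. Let $X$ be a compact nonpositively curved cube complex with hyperbolic fundamental group. Let $Y_i\to X$ be finitely many local isometries of compact complexes, each deformation retracting to a closed geodesic. Assume:

* a lift $\widetilde Y_i$ meets any different lift $\widetilde Y_j$, and the carrier of any hyperplane disjoint from $\widetilde Y_i$, in a set of diameter $<\operatorname{sys}(Y_i)/20$;
* each hyperplane of $Y_i$ has contractible complement and an embedded carrier of diameter $<\operatorname{sys}(Y_i)/20$.

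Then $\pi_1X/\langle\!\langle\pi_1Y_i\rangle\!\rangle$ is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex. Each $Y_i$ embeds in the corresponding cover of $X$. Every nontrivial torsion element of the quotient is the image of some $g$ such that $\langle g\rangle$ contains a conjugate of some $\pi_1Y_i$.

A *proper power* is an element $y^l$ with $l\ge2$. In particular, the identity is a proper power. The relators below are modelled on those of Ol'shanskii [O2].

**Proposition 3.1.** *Let $G\in\mathcal C$, let $H\le G$ be non-cyclic, and let $t_1,\dots,t_k\in G$. Let $P\subset G$ be a finite set containing no proper power. There are $h_j\in H$ such that $\bar G=G/\langle\!\langle t_1h_1,\dots,t_kh_k\rangle\!\rangle$ is hyperbolic, acts freely and cocompactly on a CAT(0) cube complex, and no element of $P$ becomes a proper power in $\bar G$.*

*Proof.* Choose $1\ne u\in H$. The maximal cyclic subgroup $E$ containing $u$ is malnormal. Choose $v\in H\setminus E$ and $c_j\in\{t_j,t_jv\}\setminus E$. Use the cubulation given by Proposition 2.2 for $P\cup\{u\}$, and let $\alpha$ be an axis of $E$.

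By an *overlap* of two sets we mean the intersection of their $\rho$-neighbourhoods, for a fixed $\rho$. Distinct translates of $\alpha$ have uniformly bounded overlap. So do $\alpha$ and any hyperplane $W$. Indeed, a long overlap would make many of the $u^iW$ meet one ball, so two of them would coincide. The same statements hold for axes of elements of $P$.

Put $s=1000$. For large $n$, let $n_{ji}$ ($j\le k$, $i\le s$) be the $ks$ multiples of $n$ in $(ksn,2ksn]$, and set
$$r_j=c_ju^{n_{j1}}vu^{n_{j2}}\cdots vu^{n_{js}}\in t_jH.$$
Let $\lambda$ be the translation length of $u^{ksn}$. Below, $O(1)$ denotes bounds independent of $n$.

The word $r_j$ determines an $r_j$-invariant path $\ell_j$. It consists of *blocks*, lying on translates of $\alpha$ and having lengths in $(\lambda,2\lambda]$, joined by paths of length $O(1)$. Consecutive blocks lie on distinct translates. By the local-to-global principle, $\ell_j$ is within Hausdorff distance $O(1)$ of an axis of $r_j$, and hence of the convex hull $\widetilde Y_j$ of this axis. The translation length of $r_j$ is at least $s\lambda-O(1)$.

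*Claim. For large $n$, if $\ell_j$ and $g\ell_{j'}$ have an overlap of diameter at least $12\lambda$, then $j=j'$ and $g\in\langle r_j\rangle$.*

The paths fellow-travel along four consecutive blocks of $\ell_j$. Let $\beta,\beta'$ be the middle two. Some block of $g\ell_{j'}$ follows $\beta$ for length at least $\lambda/5$, so it lies on the same translate of $\alpha$. Both paths leave this translate within $O(1)$ of the ends of their blocks. Hence the two blocks have the same endpoints up to $O(1)$, and therefore the same exponent.

Thus $j=j'$. After multiplying $g$ on the right by a power of $r_j$, the block matching $\beta$ is $g\beta$. The block matching $\beta'$ is adjacent to $g\beta$ and has the exponent of $\beta'$, so it is $g\beta'$. Then $g$ stabilizes two distinct translates of $\alpha$, so $g=1$. This proves the claim.

In particular $\langle r_j\rangle$ is maximal cyclic. Put $Y_j=\langle r_j\rangle\backslash\widetilde Y_j$. It is compact and deformation retracts to the image of the axis. Distinct lifts meet in diameter $<13\lambda$. Every hyperplane carrier meets $\widetilde Y_j$ in diameter $O(1)$, since a long subpath of $\ell_j$ contains a long part of a block.

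For large $n$, the carriers of the $\langle r_j\rangle$-translates of a hyperplane of $\widetilde Y_j$ are therefore disjoint. So its carrier embeds in $Y_j$. Its complement in $Y_j$ is homeomorphic to the convex region between two consecutive translates, hence contractible. Thus (F3) applies, and $\bar G$ is torsion-free, hyperbolic and cocompactly cubulated.

Let $e\in P$. A translate of an axis of $e$ overlaps $\ell_j$ in diameter $<13\lambda$. Otherwise the claim would put a conjugate of $e$ in $\langle r_j\rangle$, which is impossible for large $n$. Fix such an $n$. For every sufficiently large $q$, (F3) also applies with the additional relator $e^q$. In the resulting group, $e$ has order exactly $q$, and every torsion element has order dividing $q$.

If $e=y^l$ in $\bar G$ with $l$ prime, choose $q$ divisible by $l$. Then $y$ acquires order $ql$, a contradiction. ∎

*Proof of Theorem A.* Enumerate the pairs $(x_n,y_n)$, $n\ge1$, of elements of $G_0\in\mathcal C$. We construct successive quotients $G_n\in\mathcal C$, with finite-index normal subgroups $N_n$ and finite sets $P_n$ containing no proper power. Begin with $P_0=\emptyset$ and with $G_0/N_0$ non-abelian.

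At step $n$, choose a finite-index $N\lhd G_{n-1}$ inside $N_{n-1}$. If $x_n\ne1$ in $G_{n-1}$, require $x_n\notin N$, and add to $P_{n-1}$ a generator $e_n$ of the centralizer of $x_n$.

If $\langle x_n,y_n\rangle$ is cyclic, put $G_n=G_{n-1}$. Otherwise apply Proposition 3.1 with $H=\langle x_n,y_n\rangle\cap N$, generators $t_j$ of $N$, and the enlarged set $P_{n-1}$. Let $N_n$ and $P_n$ be the images of $N$ and of that set.

The relators lie in $N$, so $G_n/N_n=G_{n-1}/N$. Hence $G_n$ is non-abelian and lies in $\mathcal C$. In $G_n$, the subgroup $\langle x_n,y_n\rangle$ is cyclic or contains $N_n$.

The direct limit $\Gamma$ is torsion-free. It maps onto every $G_n/N_n$, so it is non-abelian and residually finite. Every 2-generated subgroup is cyclic or of finite index.

Suppose $x_n\ne1$ in $\Gamma$. For $m\ge n$, its centralizer in $G_m$ is cyclic and contains $e_n$, which is not a proper power. Hence $C_\Gamma(x_n)=\langle e_n\rangle$. A subgroup of infinite index is abelian, because any two of its elements generate a cyclic group. It is therefore cyclic.

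All subgroups of $\Gamma$ are thus finitely generated. If $\Gamma$ were virtually polycyclic, it would have a nontrivial abelian normal subgroup. This subgroup would be cyclic, with cyclic centralizer of index at most 2. But a torsion-free virtually cyclic group is cyclic, and $\Gamma$ is not. ∎

## 4. Admissible 2-complexes

Fix a prime $p$. Homology has coefficients in $\mathbb F=\mathbb F_p$ unless stated otherwise. A *complex* $X$ is a finite connected 2-complex, triangulated when we use cup products. Write $b(X)=\dim H_2(X)$.

Let $\Pi(X)$ be the pro-$p$ completion of $\pi_1X$. A *$p$-cover* is the cover $X_U$ given by an open subgroup $U\le\Pi(X)$. It is a tower of regular covers of degree $p$. An *elevation* of a loop is a component of its pullback to a cover.

We use standard facts about pro-$p$ groups [RZ]. The map $H_2(X)\to H_2(\Pi(X))$ is onto. A pro-$p$ group with $H_2=0$ is free. Maximal procyclic subgroups of free pro-$p$ groups are malnormal.

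**Lemma 4.1.** *Let $X'\to X$ be a regular $p$-cover with group $Q$.*

1. *We have $b(X)\le b(X')\le|Q|\,b(X)$. This remains true after attaching discs along finitely many loops in $X$ and along all their elevations in $X'$.*
2. *We have $b(X')=b(X)$ if and only if the cap product $H^1(Q)\otimes H_2(X)\to H_1(X)$ is injective. In that case, if $Q\ne1$, the map $H_2(X')\to H_2(X)$ is zero.*

*Proof.* With or without the discs, the $Q$-invariant 2-cycles upstairs are exactly the pullbacks of 2-cycles downstairs. An $\mathbb FQ$-module $A$ embeds in a free module of rank $\dim A^Q$. This gives (1).

Let $S\subset\mathbb FQ$ be the second term of the socle series, so that $0\to\mathbb F\to S\to H^1(Q)\to0$ is exact. If $A\neq A^Q$ then $(A/A^Q)^Q\ne0$. So $H_2(X;\mathbb FQ)=H_2(X;\mathbb F)$ if and only if $H_2(X;S)=H_2(X;\mathbb F)$. The latter says that the connecting map, which is the cap product, is injective. Finally, pullback followed by projection is multiplication by $|Q|$. ∎

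**Definition.** A complex $X$ is *admissible* if $b(X)>0$ and there is an epimorphism $\pi:\Pi(X)\to F$ onto a non-abelian free pro-$p$ group such that $b(X_E)$ is bounded over all open $E\le F$. Here $X_E$ means $X_{\pi^{-1}(E)}$.

Closed orientable surfaces of genus at least 2 are admissible.

**Lemma 4.2.** *Let $X$ be admissible and $\Pi=\Pi(X)$.*

1. *Every $p$-cover of $X$ is admissible.*
2. *$\Pi$ is torsion-free, and the commensurator of a nontrivial procyclic subgroup is procyclic.*
3. *The inverse limit of the chain complexes of the $p$-covers is a free $\mathbb F[[\Pi]]$-resolution of $\mathbb F$.*
4. *A loop that is nontrivial in $\Pi$ has, in some $p$-cover, an elevation of infinite order in integral homology.*

*Proof.* (1) Restrict $\pi$ and use Lemma 4.1(1).

(2), (3). Let $H\le\Pi$ be closed, with $\pi(H)$ of infinite index, and let $U\ge H$ be open. Among the open $E$ with $\pi(H)\le E\le\pi(U)$, choose one maximizing $b((X_U)_E)$. Then pass to a subgroup of index $p$ in $E$ containing $\pi(H)$. By Lemma 4.1(2), this gives an open $U'$ with $H\le U'\le U$ for which $H_2(X_{U'})\to H_2(X_U)$ is zero.

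Hence $H_2(H)=0$, and $H$ is free. In particular $\Pi$ is torsion-free. The case $H=1$ gives (3).

Let $C$ be the commensurator of $\overline{\langle a\rangle}\ne1$. If $\pi(a)\ne1$, then $\pi(C)$ lies in a procyclic group. If $\pi(a)=1$ and $c\in C$, then $\overline{\langle a,c\rangle}$ is free, hence procyclic, so $\pi(c)=1$. In both cases $C$ lies in a free pro-$p$ subgroup, so it is procyclic.

(4) Let $g$ be the loop. If $\pi(g)\ne1$, take the last term $E$ of the Frattini series of $F$ containing $\pi(g)$. Then $\pi(g)$ has infinite order in $E^{\rm ab}$.

Now let $g\in K=\ker\pi$. Passing to the last term of the Frattini series of $\Pi$ containing $g$, we may assume $g\neq0$ in $H_1(X)$. Let $V\ne0$ be the closed $F$-submodule generated by $g$ in $H_1(K)=\varprojlim H_1(X_E)$.

Suppose all lifts of $g$ to all $X_E$ have finite order in integral homology. By universal coefficients, their span in $H_1(X_E)$ has dimension at most $b(X_E)$. So $V$ is finite.

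Since $E$ is free, $H_1(E;V)$ embeds in $H_1(E;H_1(K))$. By the Hochschild–Serre spectral sequence, the latter is a quotient of $H_2(\pi^{-1}E)$. Therefore
$$(\operatorname{rank}E-1)\dim V\le\dim H_1(E;V)\le b(X_E)$$
for every $E$. This contradicts boundedness. ∎

## 5. A pro-$p$ filling theorem

Subgroups $C_1,\dots,C_m$ form a *malnormal family* if $C_i\cap gC_jg^{-1}\ne1$ implies $i=j$ and $g\in C_i$.

**Theorem 5.1.** *Let $X$ be admissible. Let $\gamma_1,\dots,\gamma_m$ be loops that topologically generate a malnormal family of nontrivial subgroups $C_i\le\Pi(X)$. There is a $p$-cover $X'$ in which all elevations of all the $\gamma_i$ have the same degree, and such that attaching discs along these elevations gives an admissible complex.*

Throughout the proof we replace $X$ by $p$-covers and the loops by all their elevations. This preserves the hypotheses. The original degrees reappear only in Step 7. The use of long cyclic covers to obtain free quotients goes back to Baumslag–Pride [BP]; see also [OO].

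### Notation

An epimorphism $\varphi:\pi_1X\to\mathbb Z$ gives an infinite cyclic cover $Y$ with deck generator $t$. Fix a height function $h$ on its vertices with $h(tv)=h(v)+1$. Put $X_n=Y/\langle t^n\rangle$, where **$n$ always denotes a power of $p$**. On a $p$-cover $X'$ we restrict and rescale $\varphi$, obtaining a finite cover $Y'\to Y$.

A *finite cocycle* is a finitely supported 1-cocycle on $Y$. A class in $H^1(X)$ is *local* if it is represented by $\sum_jt^j\alpha$ for a finite cocycle $\alpha$. The class of $\varphi$ modulo $p$ is local, and local classes pull back to local classes.

Let $\mathcal Z(Y)=\bigcup_nH_2(X_n)$, regarded as a space of periodic 2-cycles on $Y$. Call $\varphi$ *good* if:

* **(G1)** $H_2(Y)=0$;
* **(G2)** for each $0\ne z\in\mathcal Z(Y)$ there are finite cocycles $\alpha,\beta$ with $\langle\alpha\cup\beta,z\rangle\ne0$.

Condition (G1) says that $\delta:C^1_c(Y)\to C^2_c(Y)$ becomes surjective over $\mathbb F(t)$. Then $H^2_c(Y)$ is finite-dimensional, and $\mathcal Z(Y)$ is dual to its generalized 1-eigenspace for $t$.

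We shall use the following observation.

$(*)$ *Suppose $t^nz=z$, $\langle\alpha\cup\beta,z\rangle\ne0$ and $0\ne f\in\mathbb F[t^{\pm n}]$. Then $\langle f\alpha\cup t^{nj}\beta,z\rangle\ne0$ for some $j$. The same holds with the roles of $\alpha,\beta$ exchanged.*

Indeed, replacing $\alpha$ by $f\alpha$ multiplies the nonzero Laurent polynomial $\sum_j\langle\alpha\cup t^{nj}\beta,z\rangle t^{nj}$ by $f$.

### Step 1. After passing to a cover, some good $\varphi$ is positive on all the loops.

By Lemma 4.2(4), passing to a regular $p$-cover makes every loop have infinite order in integral homology. Next replace $X$ by an $X_E$ for which $b=b(X_E)$ is maximal and $\operatorname{rank}E>2b$, and rename $E$ as $F$. By Lemma 4.1,
$$H^1(F)\otimes H_2(X)\to H_1(X)\quad\text{is injective.}\tag{2}$$

A nonzero class in $H^1(F)$ lifts to $\mathbb Z_p$, so its pullback to $X$ lifts to an integral class $\varphi$. Adding $p$ times a suitable integral class makes $\varphi$ nonzero on every loop. Divide by an integer prime to $p$ to make $\varphi$ surjective, and reverse loops to make it positive on them.

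By (2) and Lemma 4.1, $b(X_n)=b$ for all $n$, so $\mathcal Z(Y)=H_2(X)$. The module $H_2(Y)$ is free over $\mathbb F[t^{\pm1}]$, and $H_2(Y)/(t^n-1)$ embeds in $H_2(X_n)$. This gives (G1).

The exact sequence
$$H^1_c(Y)\to H^1(X)\to H^2_c(Y)\xrightarrow{\,t-1\,}H^2_c(Y)\to H^2(X)\to0$$
shows that the local classes have codimension $b$. By (2), the form $\langle\,\cdot\cup\cdot\,,z\rangle$ has rank $>2b$ for each $z\ne0$. So it does not vanish on the local classes. This gives (G2).

### Step 2. Goodness passes to $p$-covers.

It suffices to treat a cover of degree $p$ with $Y'\neq Y$. Then $Y'\to Y$ has a deck generator $\tau$ of order $p$ commuting with $t$. Every nonzero $\mathbb F\langle\tau\rangle$-module has a nonzero invariant vector, and invariant cycles are pullbacks. This gives (G1) for $Y'$.

It also shows that if (G2) fails for $Y'$, it fails for the pullback $z'$ of some $0\ne z\in\mathcal Z(Y)$. Choose $n$ with $t^nz=z$, and choose $\alpha,\beta$ for $z$ as in (G2).

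Over $\mathbb F(t^n)$, the map $C^1_c(Y')\to C^2_c(Y')$ is a surjection of free $\mathbb F(t^n)\langle\tau\rangle$-modules, so it splits. Taking coinvariants, we see that $f\alpha$ is the pushforward of a finite cocycle $\alpha'$ on $Y'$ for some $0\ne f\in\mathbb F[t^{\pm n}]$. By $(*)$ and the projection formula, $\alpha'$ and the pullback of a translate of $\beta$ have nonzero cup product on $z'$. This proves (G2).

### Step 3. Local covers are cofinal.

A *local step* is a cover of degree $p$ defined by a nonzero local class. A *local cover* is a finite tower of local steps. For example, $X_n$ is a local cover. We claim that every $p$-cover is dominated by a local cover. By induction and Step 2, it suffices to show that every class $c\in H^1(X)$ becomes local in some local cover.

Regard $c$ as a $t$-invariant cocycle on $Y$. Let $c^+$ be its restriction to the edges of nonnegative height. Then $\delta c^+$ is finitely supported, and its class in $H^2_c(Y)$ is fixed by $t$.

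Cup products of finite cocycles span a $t$-invariant subspace of $H^2_c(Y)$. By (G2), this subspace contains the generalized 1-eigenspace. Hence
$$\delta c^+=\sum_i\alpha_i\cup\beta_i+\delta f,$$
with $\alpha_i,\beta_i$ finite cocycles and $f$ a finitely supported 1-cochain.

For large $n$, replacing $\alpha_i$ by $\sum_jt^{nj}\alpha_i$ does not change $\alpha_i\cup\beta_i$. These sums define local classes on $X_n$. So in some local cover $X'$ they become coboundaries $\delta a_i$. On $Y'$, the cochain
$$\tilde c=c^+-f-\sum_ia_i\cup\beta_i$$
is a cocycle. It vanishes at very negative heights and equals $c$ at very positive heights. If $t'$ is the deck generator of $Y'\to X'$, then $\tilde c-t'\tilde c$ is a finite cocycle whose translates sum to $c$. So $c$ is local on $X'$.

### Step 4. Separating the loops.

A *line* is a component of the pullback of one of our loops to $Y$. There are finitely many lines, and along each the height runs from $-\infty$ to $+\infty$. A finite cocycle can be evaluated on a line. We show that, after passing to a $p$-cover, the following holds.

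**(P)** *For each line $\ell$ there are integral finite cocycles $a,a'$ taking only the values $0,1$ on lines, with the following property. The set $B$ of lines on which both equal $1$ contains $\ell$, has size prime to $p$, and lies over a single elevation in each $X_n$.*

Call two lines *equivalent* if all $\mathbb F$-valued finite cocycles agree on them. Equivalent lines in a cover have equivalent images.

*In a local step, distinct lifts of a line are inequivalent.* To see this, let the step be defined by $\sum_jt^j\alpha$, and assume $Y'\ne Y$. On $Y'$ this cocycle is $\delta\sigma$, where $\sigma\circ\tau=\sigma+1$ for a deck generator $\tau$ of $Y'\to Y$. Then
$$\eta=\delta(\sigma\,1_{h\ge0})-\sum_{j\ge0}t^j\alpha$$
is a finite cocycle, and $\eta(\tau\ell')=\eta(\ell')+1$ for each line $\ell'$ of $Y'$.

Extend $\varphi$ to $\Pi(X)\to\mathbb Z_p$. Let $K$ be its kernel and $\Pi^\sharp$ the preimage of $\mathbb Z$. Put
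$$\mathcal L=\bigsqcup_i\Pi^\sharp/\langle\gamma_i\rangle,$$
using abstract cyclic subgroups. The group $K$ acts freely on $\mathcal L$ with finitely many orbits. Since $\pi_1Y$ is dense in $K$, the set of lines for $X_U$ is $(U\cap K)\backslash\mathcal L$. So $\mathcal L$ is the inverse limit of these finite sets.

Write $\ell\sim\ell'$ if the images of $\ell,\ell'\in\mathcal L$ are equivalent in every $p$-cover. This relation is $\Pi^\sharp$-invariant. By Step 3 there is a cofinal tower of local steps. At every level of this tower, distinct lines over the same line of $Y$ are inequivalent. So each $\sim$-class injects into the set of lines of $Y$, and is finite.

Let $\ell=g\langle\gamma_i\rangle$. A nontrivial power of $g\gamma_ig^{-1}$ fixes every member of the class of $\ell$. By malnormality, this class lies in $g(C_i\cap\Pi^\sharp)/\langle\gamma_i\rangle$. The latter set has size equal to the prime-to-$p$ part of $\varphi(\gamma_i)$, and $g(C_i\cap\Pi^\sharp)g^{-1}$ acts transitively on it. Hence:

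> Every $\sim$-class has size prime to $p$ and lies over a single elevation in every $p$-cover.

If two lines of $Y$ have equivalent lifts at every level of the tower, compactness shows that they are the images of a $\sim$-pair. So at a sufficiently high level, every equivalent pair lies over the image of a $\sim$-pair.

At that level, each $\sim$-class maps onto an equivalence class. Indeed, suppose a line $\ell_1$ is equivalent to the image of $\ell\in\mathcal L$. Since $K$ is transitive on the fibres over lines of $Y$, some $\ell'\sim\ell$ lies over the same line of $Y$ as $\ell_1$. The image of $\ell'$ is equivalent to $\ell_1$, so it equals $\ell_1$.

Replace $X$ by this level. Choose a finite cocycle $\theta$, with values in a finite $\mathbb F$-vector space $V$, that distinguishes inequivalent lines. For large $n$, let $X'$ be a component of the $V$-cover of $X_n$ defined by $\sum_jt^{nj}\theta$.

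The integral cocycles $\omega^\pm=\delta1_{h\ge\pm n/2}$ are supported far from all $t^{nj}\theta$. Their pullbacks therefore split into cocycles $\omega^\pm_v$, one for each sheet $v\in V$. A line of $Y'$ over $\ell$ has value $1$ on one $\omega^-_v$ and on $\omega^+_{v+\theta(\ell)}$, and value $0$ on the others.

Take these two cocycles as $a,a'$. The lines on which both equal $1$ lie over lines equivalent to $\ell$, with at most one over each. They include the image of a $\sim$-class, so they are exactly that image. Thus (P) holds for $X'$, which we rename $X$.

### Step 5. Isolating one elevation.

Take $a,a',B$ as in (P). Some positive power of $t$ fixes every line. Translating $a'$ by such a power, assume that it is supported far above $a$. Choose $N$ much larger still, with $t^N$ fixing every line, and put
$$\alpha=a-t^Na,\qquad\beta=a'-t^Na'.\tag{3}$$
These cocycles vanish on every line, and no cell meets both supports. Labelling each edge $e$ by $x^{\alpha(e)}y^{\beta(e)}$ therefore gives a cocycle with values in the free group $F(x,y)$. It reads $[x,y]=xyx^{-1}y^{-1}$ along the lines in $B$, and $1$ along the other lines.

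For large $n$ this labelling descends to $X_n$. So for each elevation $L$ in $X_n$ there is a homomorphism
$$\rho_L:\pi_1X_n\to F(x,y)$$
that sends $L$ to a conjugate of $[x,y]^d$, with $p\nmid d$, and kills every other elevation.

### Step 6. The filled cyclic covers are admissible.

Let $X_n^+$ be $X_n$ with discs attached along all elevations. Let $Y^+$ be $Y$ with a half-plane attached along each line. It is the infinite cyclic cover of $X_n^+$ minus the centres of the discs.

The space $\mathcal Z^+=\bigcup_nH_2(X_n^+)$ of periodic cycles on $Y^+$ is finite-dimensional. Indeed, there are finitely many half-planes, and the cycles with coefficient zero on all of them form $\mathcal Z(Y)$. Replacing $X$ by some $X_n$, assume that $t$ fixes $\mathcal Z^+$ pointwise.

*For each $0\ne z\in\mathcal Z^+$ there are compactly supported cocycles $\alpha_z,\beta_z$ on $Y^+$, with $\alpha_z$ integral, such that $\langle\alpha_z\cup\beta_z,z\rangle\ne0$.*

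To prove this, note that a finite cocycle vanishing on every line extends to $Y^+$ with compact support. There are two cases.

* Suppose $z$ has a nonzero coefficient $z_\ell$ on the half-plane of $\ell$. Use (3). The cup product vanishes on $Y$. On a half-plane, it evaluates to the signed area enclosed by the boundary word in $\mathbb Z^2$. The coefficient of $z$ is constant on $B$, so the total is $\pm|B|z_\ell\ne0$.
* Suppose $z\in\mathcal Z(Y)$. Take $\alpha,\beta$ from (G2). By (G1) and Nakayama's lemma, the integral coboundary map $C^1_c\to C^2_c$ is split surjective over the local ring $\mathbb Z[t^{\pm1}]_{(p)}$. Hence $f\alpha$ lifts to an integral finite cocycle for some $0\ne f\in\mathbb F[t^{\pm1}]$. Multiply this lift and $\beta$ by $1-t^N$, so that both vanish on all lines, and apply $(*)$.

The set $\mathcal Z^+$ is finite. Translate the pairs $(\alpha_z,\beta_z)$ far apart from each other, and put $A=\sum_z\alpha_z$. Let $A'=t^jA$ be a distant translate. For large $n$, all these cocycles descend to $X_n^+$ with no new intersections of supports. The labelling $x^{A}y^{A'}$ defines a homomorphism $\pi_1X_n^+\to F(x,y)$.

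For $(z,z')\ne(0,0)$ in $H_2(X_n^+)^2$ we have
$$A\cap z+A'\cap z'\ne0,$$
as evaluation on $\beta_z$ or on $t^j\beta_{z'}$ shows. Since $H_2(X_n^+)\supseteq H_2(X_n)\ne0$, the classes $A,A'$ are independent modulo $p$. So $\Pi(X_n^+)$ maps onto the free pro-$p$ group of rank 2. By Lemma 4.1, $b$ is constant on the associated covers. Thus $X_n^+$ is admissible.

### Step 7. Equalizing the degrees.

Fix $n$ large enough for Steps 5 and 6. Let $q_L$ be the degree of an elevation $L$ in $X_n$ over the original loop, and let $q=\max q_L$. These numbers are powers of $p$.

Compose $\rho_L$ with the standard map from $F(x,y)$ to the Heisenberg group over $\mathbb Z/(q/q_L)$. The product of these maps sends each $L$ to an element of order exactly $q/q_L$. Its kernel defines a regular $p$-cover $X'\to X_n$ in which every elevation of an original loop has degree $q$.

Let $X'^+$ be $X'$ with the discs attached. The branched cover $X'^+\to X_n^+$ maps $\Pi(X'^+)$ onto an open subgroup of the free pro-$p$ group from Step 6. For open $E$ in this image, Lemma 4.1(1) gives
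$$0<b((X'^+)_E)\le\deg(X'/X_n)\;b((X_n^+)_E).$$
So $X'^+$ is admissible. This proves Theorem 5.1. ∎

## 6. Proof of Theorem B

Now let $p$ be odd. Let $\Phi$ be the free pro-$p$ group on $x,y$. For a quotient $G$ of $\Phi$, let $D_G$ be the abstract subgroup generated by $x,y$.

A *stage* consists of:

* a pro-$p$ presentation $G=\langle x,y\mid c_1^{e_1},\dots,c_r^{e_r}\rangle$, where $c_i\in\Phi$ has order exactly $e_i>1$ in $G$;
* an open normal subgroup $N\le G$;
* an admissible complex $X$, with an epimorphism $\pi_1X\to N\cap D_G$ inducing $\Pi(X)\cong N$, such that
$$\chi(X)=|G:N|\Big(-1+\sum_i1/e_i\Big).\tag{4}$$

We may always shrink $N$, replacing $X$ by the corresponding cover.

An initial stage is $G=\langle x,y\mid[x,y]^p\rangle$, with $N$ the kernel of the map onto the Heisenberg group over $\mathbb F$. Here $X$ is the corresponding closed orientable hyperbolic surface, which covers the torus with one cone point of order $p$.

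The next lemma adapts the classical argument on torsion in aspherical presentations, due to Serre and Huebschmann [Hu].

**Lemma 6.1.** *In a stage, every torsion element is conjugate into some $\langle c_i\rangle$. Every nontrivial element of $\langle c_i\rangle$ has centralizer $\langle c_i\rangle$.*

*Proof.* Let $R=\ker(\Phi\to G)$ and $M=R/R^p[R,R]$. There is an exact sequence
$$0\to M\to\mathbb F[[G]]^2\to\mathbb F[[G]]\to\mathbb F\to0,\tag{5}$$
and the relators give a surjection $\bigoplus_i\mathbb F[[G/\langle c_i\rangle]]\to M$.

By Lemma 4.2(3) and Schanuel's lemma, $M$ is free over the local ring $\mathbb F[[N]]$, of rank $\chi(X)+|G:N|$. By (4) this rank is $\sum_i|G:N|/e_i$. The source of the surjection is free of the same rank, because $N$ is torsion-free. So the surjection is an isomorphism.

Let $g$ have order $p$. If $g$ acted freely on $\bigsqcup G/\langle c_i\rangle$, then (5) would be a finite resolution of $\mathbb F$ by free profinite $\mathbb F\langle g\rangle$-modules, which is impossible. So, up to conjugacy and powers, $g$ is the image of $w=c_i^{e_i/p}$.

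Suppose the image of $h\in\Phi$ centralizes $g$. Then $hwh^{-1}=mw$ with $m\in R$. Taking $p$-th powers gives, in $M$,
$$h\varepsilon=(1+g+\dots+g^{p-1})m+\varepsilon,$$
where $\varepsilon$ corresponds to the coset $\langle c_i\rangle$.

Project to $\mathbb F[G/U\langle c_i\rangle]$ for an open normal subgroup $U$. The base coset is fixed by $g$, so its coefficient in the first term on the right is zero. Hence $h$ maps into $U\langle c_i\rangle$ for every $U$. Thus $C_G(g)=\langle c_i\rangle$.

Both assertions follow, since every nontrivial torsion element has a power of order $p$. ∎

**Lemma 6.2.** *Let $(G,N,X)$ be a stage, and let $g\in D_G$ have infinite order. Adding one relator $c^e$, lying in $N$, gives a stage in which $g$ has finite order. Its distinguished subgroup lies in the image of $N$.*

*Proof.* Let $C$ be the commensurator of $\overline{\langle g\rangle}$ in $G$. By Lemma 4.2(2), $C\cap N\cong\mathbb Z_p$. As $p$ is odd, the finite $p$-group $C/(C\cap N)$ acts trivially on it, so $C\cap N$ is central in $C$.

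By Lemma 6.1, $C$ is then torsion-free. By Schur's theorem its derived subgroup is finite, hence trivial. So $C=\overline{\langle c\rangle}\cong\mathbb Z_p$. Being its own commensurator, $C$ is malnormal.

Shrink $N$ so that $c\notin N$ and $C\cap N\le\overline{\langle g\rangle}$. Then an integer power of $g$ topologically generates $C\cap N$. Conjugate this power by representatives in $D_G$ of $G/CN$. We obtain $|G:CN|$ loops in $X$ that generate a malnormal family in $N$.

Apply Theorem 5.1, obtaining $X'=X_U$ and a common degree $q$. Put $e=q\,|C:C\cap N|$. Every $G$-conjugate of $C$ meets $U$ in its subgroup of index $e$. These intersections are exactly the $U$-conjugates of the closed subgroups generated by the elevations. Hence the closed normal closure $T$ of $c^e$ in $G$ lies in $U$, and
$$U/T=\Pi(X'^+).$$

In $G/T$, the element $c$ has order exactly $e$. The $c_i$ keep their orders, because $U$ is torsion-free. The image of $\pi_1X'^+$ is $(U/T)\cap D_{G/T}$. The number of discs attached is
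$$|G:CN|\,|N:U|/q=|G:U|/e,$$
so the analogue of (4) holds for $X'^+$. Passing to an open subgroup of $U/T$ that is normal in $G/T$ gives the required stage. ∎

*Proof of Theorem B.* Enumerate the words $w_1,w_2,\dots$ in $x^{\pm1},y^{\pm1}$, and start from the initial stage. At step $j$, shrink the current $N$ so that $|G:N|>j$, and so that $w_j\notin N$ if $w_j\ne1$ in $G$. If $w_j$ has infinite order, apply Lemma 6.2. The finite quotient $G/N$ chosen at this step remains a quotient of every later stage.

Let $\Gamma$ be the direct limit of the abstract groups $D_G$. It is a 2-generated $p$-group, and it maps onto all the chosen finite quotients. So it is infinite and residually finite.

Let $1\ne w\in\Gamma$. From some stage on, $w$ lies in a conjugate of one fixed $\langle c_i\rangle$. By Lemma 6.1, its centralizer at every later stage is cyclic of order $e_i$. Any finite subset of $C_\Gamma(w)$ already commutes with $w$ at some stage, so it generates a cyclic group of order at most $e_i$. Therefore $C_\Gamma(w)$ is finite cyclic. ∎
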